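# One-phase cones with any number of free boundary components, in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ and every $k\ge1$, the one-phase free boundary problem in $\mathbb R^n$ has a homogeneous solution whose link is smooth and has exactly $k$ boundary components. For $k\ge 3$ this was known only for $n=3$ with $k$ large, and for $n=4$ with $k$ a large square. The proof uses a compactness theorem and degree theory in place of gluing.

## 1. Introduction

Let $n=d+1\ge3$. We study connected smooth domains $\Omega\subset S^d$ carrying a solution of
$$\Delta_Su+\lambda u=0,\quad u>0\ \text{ in }\Omega,\qquad u=0,\quad|\nabla_Su|=1\ \text{ on }\partial\Omega. \tag{1}$$
These are the extremal domains for the first Dirichlet eigenvalue. If $\lambda=d$, then $|x|\,u(x/|x|)$ solves the one-phase problem in $\mathbb R^n$, and its free boundary is smooth away from the origin. We call it a *one-phase cone* with *link* $\Omega$.

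### Known results

* Cones obtained by ODE reduction appear in [AC, DJ, Ho, FTW, CV]. Firester, Tsiamis and Zhao [FTZ] construct cones from every isoparametric foliation, and note that this recovers all earlier examples except those of [HKM]. All these links have one or two boundary components.
* For $n=3$, a link with one or two boundary components is rotationally symmetric (Souam [So], Parise–Zhu [PZ]).
* Hines, Kolesar and McGrath [HKM] answered a question of Jerison and Kamburov [JK] by gluing. For all **sufficiently large** $k$, they construct a $D_k\times\mathbb Z_2$-invariant link in $S^2$ with $k$ holes on the equator and two at the poles. They also construct a link in $S^3$ with $k^2$ holes.

To my knowledge, no link with three boundary components was known in any dimension, and none with more than two was known for $n\ge5$.

### New results

Let $G=D_k\times O(d-1)$ act on $\mathbb R^{d+1}=\mathbb C\times\mathbb R^{d-1}$, where $D_k$ is the dihedral group of order $2k$.

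**Theorem A.** *Let $d\ge2$, $k\ge3$ and $0<\Lambda\le d$. There is a $G$-invariant domain $\Omega\subset S^d$ with real-analytic boundary on which (1) is solvable with $\lambda=\Lambda$, and whose complement has exactly $k$ components. If $d=2$, these are strictly convex discs centred on the equator. If $d\ge3$, they are strictly mean convex and diffeomorphic to $\overline{\mathbb D}\times S^{d-2}$, where $\mathbb D$ is the unit disc.*

**Corollary.** *For every $n\ge3$ and $k\ge1$ there is a one-phase cone in $\mathbb R^n$ whose link has exactly $k$ boundary components. In particular, in each dimension $n\ge3$ there are infinitely many topological types of cones with an isolated singularity.*

For $k\ge3$ take $\Lambda=d$. For $k=1,2$ take the half-space solution and the axially symmetric cone of [AC, DJ].

Together with [So, PZ], this shows that a non-rotational link in $S^2$ with $k$ boundary components exists exactly when $k\ge3$. For $d=\Lambda=2$, Theorem A also gives the domains with only equatorial holes whose existence was predicted in [HKM].

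We also remove the largeness assumption for the configuration in the main theorem of [HKM].

**Theorem B.** *For every $k\ge3$ and $0<\Lambda\le2$, problem (1) with $\lambda=\Lambda$ is solvable on a $D_k\times\mathbb Z_2$-invariant real-analytic domain in $S^2$ with exactly $k+2$ holes: $k$ on the equator and one at each pole.*

I do not claim that these coincide with the solutions of [HKM] when $k$ is large.

### Method

We leave $\lambda$ free and continue in the size of the holes. Small holes, as in Sicbaldi's work [Si], correspond to small $\lambda$, and there the degree is $\pm1$. The main point is that solutions cannot degenerate in any other way while $\lambda\le d$. The proof uses a Weinberger-type $P$-function, the Hsiang–Lawson metric [HL], and Weiss's monotonicity formula [We]. Combining conformal maps with degree theory goes back to Leray's work on wakes.

## 2. A fixed point equation

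Fix $d\ge2$ and $k\ge3$, and put $m=d-2$. Constants depend only on $d$ and $k$ unless indicated. The symbols $\nabla,\Delta,B_r,|K|$ are Euclidean. We pass to subsequences freely.

**Coordinates.** Write $x=(y,y')\in\mathbb C\times\mathbb R^{d-1}$ with $y=x_1+ix_2$. Let $e^{\sigma}=2/(1+|z|^2)$ and $g=e^{2\sigma}|dz|^2$.

* If $d\ge3$, then $z=y/(1+|y'|)$ identifies $S^d/O(d-1)$ with $\overline{\mathbb D}$. The round metric is $g+t^2g_{S^m}$, where $t=|y'|=\frac{1-|z|^2}{1+|z|^2}$. Let $P=\{0<|z|<1,\ |\arg z|<\pi/k\}$.
* If $d=2$, let $z=(x_2+ix_3)/(1+x_1)$ and $t\equiv1$. Let $P$ be the image of the lune $\{y\neq0,\ |\arg y|<\pi/k\}$.

In both cases $P\subset\mathbb D$ and $|\nabla t|\le2$. With $w=t^m$, the eigenvalue equation becomes
$$\operatorname{div}(w\nabla u)+\lambda we^{2\sigma}u=0 .$$

**Holes.** Let $X$ be the real Banach space of holomorphic functions $h$ on $\{|\zeta|>1\}$ such that $h$ is $C^{1/2}$ up to the circle, $h=O(\zeta^{-2})$ at infinity, and $h(\bar\zeta)=\overline{h(\zeta)}$. If $d=2$ we also require $h$ to be even.

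Define $\phi_h=\zeta+O(1/\zeta)$ by $\phi_h'=e^h$. Fix $\varepsilon_0>0$ such that $\phi_h$ is injective on $\{|\zeta|\ge1\}$ whenever $\|h\|\le\varepsilon_0$. For $\rho>0$ and $a\in\mathbb R$ put
$$\Phi=a+\rho\,\phi_h .$$
If $d=2$, we fix $a=0$ and omit it from the variables.

Let $\mathcal O$ be the open set of $(\rho,a,h)$ such that $\Phi$ is injective on $\{|\zeta|\ge1\}$ and the closed Jordan region $K$ bounded by $\Phi(S^1)$ lies in $P$. Put $\ell=\operatorname{diam}K$. Classical estimates for univalent functions [Po] give
$$2\rho\le\ell\le4\rho,\qquad|\Phi(\zeta)-a|\le2\rho|\zeta|. \tag{2}$$
In particular $\rho<1$. The point $a$ lies in the convex hull of $K$, so $0<a<1$ if $d\ge3$.

The $G$-orbit of the set over $K$ consists of $k$ disjoint *holes*. Let $\Omega$ be its complement, which is connected. Let $\lambda$ be the first Dirichlet eigenvalue of $\Omega$, and let $u>0$ be a first eigenfunction, extended by zero. It is $G$-invariant. Since $w\le1$, a logarithmic cutoff gives
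$$\lambda\le C/\log(1/\rho)\quad\text{for small }\rho. \tag{3}$$

**The equation.** Write $\zeta=e^{s+i\theta}$, $U=u\circ\Phi$ and $W=\log w\circ\Phi$. In the variables $(s,\theta)$, near $s=0$,
$$-\Delta U=\nabla W\cdot\nabla U+\lambda U\,e^{2\sigma\circ\Phi}|\zeta\Phi'|^2,\qquad U(0,\cdot)=0. \tag{4}$$
The coefficients are $C^{1/2}$. So $U$ is $C^{2,1/2}$ up to $s=0$, and $U_s(0,\cdot)>0$ by Hopf's lemma. Define
$$T(\theta)=\log U_s(0,\theta)-\sigma(\Phi(e^{i\theta}))=\sum_{j\ge0}T_j\cos j\theta,\qquad\Pi T=\sum_{j\ge2}T_j\zeta^{-j}.$$
Only $T_0$ depends on the normalization of $u$. If $d=2$, the odd coefficients vanish. By Privalov's theorem, $\Pi$ is bounded from $C^{1/2}$ to $X$. Set
$$\mathcal F=(T_1,\ h-\Pi T)\quad\text{if }d\ge3,\qquad\mathcal F=h-\Pi T\quad\text{if }d=2.$$

**Lemma 1.** *The maps $\lambda$ and $\mathcal F$ are continuous on $\mathcal O$, and $\mathcal F$ differs from the projection onto $(a,h)$ by a locally compact map. At a zero of $\mathcal F$, the boundary $\partial\Omega$ is real-analytic and a multiple of $u$ solves (1).*

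*Proof.* Nearby parameters give domains related by diffeomorphisms that are $C^1$-close to the identity. So $\lambda$ and the $L^2$-normalized eigenfunction vary continuously. Schauder estimates for (4) then show that $T:\mathcal O\to C^1(S^1)$ is continuous. The embedding $C^1\subset C^{1/2}$ is compact, which gives the first assertion.

On $\partial\Omega$ we have $|\nabla_Su|=\rho^{-1}e^{T-\operatorname{Re}h}$, and this is constant if $\mathcal F=0$. Moreover, $h\in C^{j,1/2}$ implies $T\in C^{j+1,1/2}$, so $h=\Pi T$ is smooth. Smooth free boundaries of (1) are analytic by [KN]. ∎

From now on, a *solution* is a zero of $\mathcal F$ **with $\lambda\le d$**, and its $u$ is normalized as in (1).

## 3. Blow-ups

**Lemma 2.** *A solution satisfies $|\nabla_Su|\le1$, and its holes are strictly mean convex.*

*Proof.* Let $Q=|\nabla_Su|^2+\frac\lambda du^2$. Bochner's formula gives
$$\tfrac12\Delta_SQ=\big|\nabla_S^2u+\tfrac\lambda du\,g_{S^d}\big|^2+(d-1)\big(1-\tfrac\lambda d\big)|\nabla_Su|^2\ge0 .$$
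Hence $Q\le1$. If $Q$ were constant, $\partial\Omega$ would be totally geodesic. This is impossible, because $\partial\Omega$ is disconnected.

Let $\nu=\nabla_Su$ be the outer normal of the holes and $H$ their mean curvature. Hopf's lemma gives $0>\partial_\nu Q=2u_{\nu\nu}=-2H$. ∎

In the spirit of [We, KW], call $(V,\chi)$ a *stationary pair* on $\mathbb R^N$ if:

* $V\ge0$ is continuous, lies in $H^1_{\rm loc}$, and is harmonic in $\{V>0\}$;
* $\chi$ takes values in $\{0,1\}$ and equals $1$ a.e. on $\{V>0\}$;
* for every $Y\in C_c^\infty(\mathbb R^N;\mathbb R^N)$,
$$\int(|\nabla V|^2+\chi)\operatorname{div}Y-2\,DY(\nabla V,\nabla V)=0 .$$

The first condition implies $\Delta V^2=2|\nabla V|^2$, by testing with $(V-\epsilon)_+\varphi$. For balls with a fixed centre, put
$$q(r)=r^{-N-1}\int_{\partial B_r}V^2,\qquad E(r)=r^{-N}\int_{B_r}(|\nabla V|^2+\chi)-q(r).$$
Radial vector fields give Weiss's formula
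$$E'(r)=2r^{-N}\int_{\partial B_r}(\partial_rV-V/r)^2. \tag{5}$$

**Lemma 3.** *If $(V,1)$ is a stationary pair and $V(x)\le C|x-x_0|$ on $\mathbb R^N$, then $V$ is $1$-homogeneous about $x_0$.*

*Proof.* Centre the balls at $x_0$. We have $rq'=2(E-|B_1|)$, so by (5) $q$ is a convex function of $\log r\in\mathbb R$. It is bounded, hence constant. Thus $E$ is constant, and (5) gives the claim. ∎

A solution satisfies
$$\Delta_Su+\lambda u=\mathcal H^{d-1}|_{\partial\Omega}\quad\text{on }S^d. \tag{6}$$
Testing (6) with a cutoff shows that $\partial\Omega$ has measure at most $Cr^{d-1}$ in each ball of radius $r$. The divergence theorem gives, for every vector field $Y$ on $S^d$,
$$\int_{S^d}(|\nabla_Su|^2-\lambda u^2+1_\Omega)\operatorname{div}Y-2\,DY(\nabla_Su,\nabla_Su)=0 .$$

Take solutions $u_j$, points $p_j\in\partial K_j$ and radii $r_j\to0$. In normal coordinates at a point over $p_j$, divide lengths and $u_j$ by $r_je^{\sigma(p_j)}$. The rescaled $u_j$ converge locally uniformly to a $1$-Lipschitz function $V$ with $V(0)=0$, harmonic where positive. By the perimeter bound, the rescaled $1_{\Omega_j}$ converge in $L^1_{\rm loc}$ to some $\chi$.

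The gradients converge in $L^2_{\rm loc}$, because $\frac12\Delta_Su^2=|\nabla_Su|^2-\lambda u^2$ and $\frac12\Delta V^2=|\nabla V|^2$. So this *blow-up* $(V,\chi)$ is a stationary pair, with $N=d$.

If $r_j/t(p_j)\to0$, the blow-up is constant in the $m$ orbit directions. We then call it *planar* and regard it as a stationary pair with $N=2$. In that case $V$ is the limit of the functions
$$u_{p,r}(z)=\frac{u(p+rz)}{re^{\sigma(p)}} .$$

If $p\in\partial K$ and $r\le\frac14\min(\ell,t(p))$, then $\partial K\cap B_r(p)$ has length at least $r$, and $t\ge t(p)/2$ on it. So (6) gives the following nondegeneracy of blow-ups:
$$r_j\le C\min(\ell_j,t(p_j))\quad\Longrightarrow\quad\Delta V(B_s)\ge cs^{N-1}\ \text{ for all small }s. \tag{7}$$

## 4. Compactness

Let $t_0=\max_Kt$. This maximum is attained on $\partial K$.

**Lemma 4.** *Every solution has $t_0\ge\ell/4$. If $|K|\ge A\ell^2$ with $A>0$, then there is $c_A>0$ such that*
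$$\min_Kt\ge c_A\ell,\qquad|K\cap B_r(p)|\ge c_Ar^2\quad(p\in K,\ r\le\ell).$$

*Proof.* Let $\hat g=w^2g$. The $\hat g$-curvature of $\partial K$ is $H/w>0$. For $d\ge3$ we have $\nabla_g^2t=-tg$ and $|\nabla t|_g^2=1-t^2$. So for all $d\ge2$ the curvature form of $\hat g$ is
$$(1+m+mt^{-2})\,dA_g>0 .$$
Thus shortest paths in $(K,\hat g)$ are geodesics, and the Bishop–Gromov inequality holds for the intrinsic distance of $K$. Gauss–Bonnet gives
$$m\int_Kt^{-2}\,dA_g\le2\pi. \tag{8}$$

*The bound on $t_0$.* This is clear if $t_0>1/2$. Otherwise $m\ge1$. A $\hat g$-geodesic has $g$-curvature vector $m(\nabla_g\log t)^\perp$. So along a $\hat g$-geodesic in $K$, parametrized by $g$-arclength,
$$\tfrac12(t^2)''=t'^2-t^2+m(1-t^2-t'^2)\ge1-2t^2\ge\tfrac12 .$$
Its $g$-length is therefore at most $\sqrt8\,t_0$. Hence $\ell\le4t_0$.

*Diameter.* Test (6) with a cutoff function of $z$ that equals $1$ on $K$ and is supported within distance $\ell$ of $K$. On its support $t\le9t_0$, so the $\hat g$-length of $\partial K$ is at most $C\ell t_0^m$. Every point of $K$ is joined to $\partial K$ by a straight segment in $K$. Hence $(K,\hat g)$ has intrinsic diameter at most $C\ell t_0^m$.

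*Area.* Assume $|K|\ge A\ell^2$. We claim that the $\hat g$-area of $K$ is at least $c_A\ell^2t_0^{2m}$. This is clear if $t\ge t_0/2$ on $K$. Otherwise $t_0\le4\ell$, so $|K\cap\{t<\eta t_0\}|\le C\eta\ell^2$, and we choose $\eta$ small.

*Density.* By Bishop–Gromov, intrinsic balls of radius $s\le\ell t_0^m$ have $\hat g$-area at least $c_As^2$. Let $r\le\frac14\min(\ell,t(p))$. Then $\frac12t(p)\le t\le\frac32t(p)$ on $B_r(p)$, so $K\cap B_r(p)$ contains the intrinsic ball of radius $r(t(p)/2)^m$ about $p$. Therefore
$$|K\cap B_r(p)|\ge c_Ar^2\qquad\text{for }r\le\tfrac14\min(\ell,t(p)). \tag{9}$$

*The bound on $\min_Kt$.* Suppose $\min_Kt\le4^{-J}t_0$ with $J\ge1$. Then $m\ge1$ and $t_0\le4\ell$. Choose $p_i\in K$ with $t(p_i)=4^{-i}t_0$ for $1\le i\le J$. The discs $B_{t(p_i)/4}(p_i)$ are disjoint, and by (9) each contributes at least $c_A$ to (8). So $J\le C_A$, which gives $\min_Kt\ge c_A\ell$. Now (9) extends to all $r\le\ell$ with a smaller constant. ∎

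Call a function $v$ *$\varepsilon$-flat* if, for some unit vector $e$,
$$(z\cdot e-\varepsilon)_+\le v\le(z\cdot e+\varepsilon)_+\quad\text{in }B_1 .$$
We use De Silva's theorem [DS, Theorem 1.1 and its proof]. Suppose $v\ge0$ solves $\Delta v=f$ in $\{v>0\}\cap B_1$ and $|\nabla v|=\kappa$ on the free boundary. Suppose $0$ is a free boundary point and $\kappa(0)=1$. There is a universal $\bar\varepsilon>0$ such that, if $v$ is $\bar\varepsilon$-flat and $\|f\|_\infty,[\kappa]_{C^{1/2}}\le\bar\varepsilon$, then the free boundary in $B_{1/2}$ is a $C^{1,\alpha}$ graph with universal bounds.

**Lemma 5.** *Suppose a solution has $|K|\ge A\ell^2$. Then each $p\in\partial K$ is the centre of a square of side $c_A\ell$ in which $\{u=0\}$ is the region under a graph. After scaling by $1/\ell$, this graph has $C^4$ norm at most $C_A$. In particular, the other holes are at distance at least $c_A'\ell$ from $K$.*

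*Proof.* Fix $\varepsilon>0$, small in terms of $A$. We claim there is $c>0$, depending on $A$ and $\varepsilon$, such that $u_{p,r}$ is always $\varepsilon$-flat for some $r\in[c\ell,\varepsilon\ell]$.

Otherwise there are $K_j$ and $p_j$ with no such $r$ in $[j^{-2}\ell_j,\varepsilon\ell_j]$. By Lemma 4, the blow-up with $r_j=\ell_j/j$ is planar. Blow it up again at $0$. The compactness argument of Section 3 yields a stationary pair $(V_0,\chi_0)$, and $V_0$ is $1$-homogeneous by (5). By (7), $V_0\not\equiv0$. Hence
$$V_0=\alpha(z\cdot e)_++\beta(-z\cdot e)_+,\qquad\alpha>0,\ \beta\ge0 .$$
By Lemma 4, $\{\chi_0=0\}$ has positive measure, so $\beta=0$. Stationarity then forces $\chi_0=1-\alpha^2$ on $\{z\cdot e<0\}$. As $\chi_0\in\{0,1\}$, we get $\alpha=1$.

A diagonal choice gives radii $r_j'\in[j^{-2}\ell_j,\varepsilon\ell_j]$ along which the rescalings converge to $(z\cdot e)_+$. Consider the connected set $Z=\overline B_1\cap\{z\cdot e\le-\varepsilon/2\}$. For large $j$, the rescaled $\partial K_j$ misses $Z$, by (7) applied at its points. The rescaled $K_j$ meets $Z$, because its part in $B_1$ has area at least $c_A$ and lies in $\{z\cdot e\le o(1)\}$. So it contains $Z$, and the rescalings are $\varepsilon$-flat. This contradiction proves the claim.

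By Lemmas 2 and 4, $|\Delta u_{p,r}|\le C_A\varepsilon$ where $u_{p,r}>0$. On the free boundary, $|\nabla u_{p,r}|=e^{\sigma(p+rz)-\sigma(p)}$. So De Silva's theorem applies. All derivatives of the coefficients of the rescaled problem are bounded, because $t(p)\ge c_A\ell$. The hodograph transform [KN] and Schauder estimates then improve the $C^{1,\alpha}$ bound to a $C^4$ bound. ∎

**Lemma 6 (no collapse).** *There is $A>0$ such that every solution has $|K|\ge A\ell^2$.*

*Proof.* Suppose $|K_j|/\ell_j^2\to0$. Choose $p_j\in\partial K_j$ where $t$ is largest, so that $t(p_j)\ge\ell_j/4$.

*Step 1: the case $\ell_j\to0$.* Blow up at $p_j$ with $r_j=\ell_j$. Take $N=2$ if $t(p_j)/\ell_j\to\infty$, and $N=d$ if this ratio is bounded. In both cases the $k$ rescaled holes have bounded diameter, and their measure tends to zero. So $\chi\equiv1$ and $V$ is harmonic outside a ball.

By Lemma 3, $V$ is $1$-homogeneous. It is therefore harmonic off the origin, hence linear. Since $V\ge0$, it vanishes, contradicting (7).

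*Step 2: if $\ell_j\ge c$, then $d=2$ and the limiting zero set is the equator.* Integrating (6) and considering $\partial K_j$ near $p_j$ gives
$$\lambda_j\int u_j=\mathcal H^{d-1}(\partial\Omega_j)\ge c .$$
So $\lambda_j\to\lambda\in(0,d]$, and $u_j\to u\not\equiv0$ uniformly. The limit $u$ has a zero.

Define $\gamma_j\in(0,1]$ by $\gamma_j(\gamma_j+d-1)=\lambda_j$, and let $V_j=|x|^{\gamma_j}u_j(x/|x|)$. This function is harmonic where positive, and $|\nabla V_j|=|x|^{\gamma_j-1}$ on its free boundary. For $Y$ supported away from $0$, the divergence theorem gives
$$\int|\nabla V_j|^2\operatorname{div}Y-2DY(\nabla V_j,\nabla V_j)=\int_{\{V_j=0\}}\operatorname{div}\big(|x|^{2\gamma_j-2}Y\big)\longrightarrow0 .$$
Let $\gamma=\lim\gamma_j>0$ and $V=|x|^\gamma u(x/|x|)$. The gradients converge strongly away from $0$, as in Section 3. Cutting off a vector field in $B_\epsilon(0)$ costs $O(\epsilon^{d+2\gamma-2})$, which tends to zero. So $(V,1)$ is a stationary pair on $\mathbb R^{d+1}$.

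Since $\gamma\le1$, we have $V(x)\le C|x-x_0|$ for every zero $x_0\ne0$, with $C$ depending on $x_0$. By Lemma 3, $V$ is $1$-homogeneous about $x_0$. Comparing growth at infinity gives $\gamma=1$. Being homogeneous about both $0$ and $x_0$, the function $V$ is invariant under translations along $\mathbb Rx_0$.

Thus $\{V=0\}$ is a linear subspace. If its codimension were at least two, it would be removable, and $V$ would be harmonic with an interior minimum. So it is a $G$-invariant hyperplane. As $k\ge3$, this forces $d=2$ and $\{V=0\}=\{x_3=0\}$.

*Step 3: the equator is excluded.* Now $b_j=\max_{K_j}x_3\to0$. We drop the index $j$. In the gnomonic coordinates $(x_2/x_1,x_3/x_1)$, the hole $K$ is uniformly bounded, convex, and symmetric in both axes. Its upper boundary is the graph of an even concave function, with maximum at least $b$, over an interval of length at least $c$. Hence
$$\int_{\partial\Omega\cap\{x_3>0\}}x_3\ge cb .$$
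The equator meets $\Omega$ in $k$ arcs of equal length $2\eta$. Apply Green's identity to $u$ and $x_3$, and use $|\nabla_Su|\le1$:
$$0\le(2-\lambda)\int_{\Omega\cap\{x_3>0\}}ux_3=\int_{\Omega\cap\{x_3=0\}}u-\int_{\partial\Omega\cap\{x_3>0\}}x_3\le k\eta^2-cb .$$
So $\eta\ge c\sqrt b$.

Blow up at a point of $\partial K$ on the equator with $r=b^{3/4}$. Since $b\ll r\ll\eta$, the other holes escape to infinity and $K$ collapses into a half-line. So $\chi\equiv1$, and $V$ is harmonic off that half-line. By Lemma 3, $V$ is $1$-homogeneous, hence linear on the slit plane. Since $V\ge0$, it vanishes, contradicting (7). ∎

**Proposition 7.**

1. *The functions $h$ of all solutions form a precompact subset of $X$. For each $\rho_0>0$, the solutions with $\rho\ge\rho_0$ form a compact subset of $\mathcal O$.*
2. *If $d\ge3$, then $\rho/\min(a,1-a)\to0$ along any sequence of solutions with $\rho\to0$.*

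*Proof.* (1) By Lemmas 5 and 6, every sequence of curves $(\partial K-a)/\rho$ subconverges in $C^3$ to an embedded curve. Apply Schauder estimates and Hopf's lemma to the Green functions $\log|\phi_h^{-1}|$. They show that the maps $\phi_h$ converge in $C^2$ up to the circle, to an injective map with nonvanishing derivative. So the functions $h$ converge in $X$.

The mirror image of $K$ in a side of the sector or lune is another hole. So Lemmas 4 and 5 give $\operatorname{dist}(K,\partial P)\ge c\ell$. If $\rho\ge\rho_0$, the limit therefore lies in $\mathcal O$, and it is a solution by Lemma 1.

(2) Blow up at scale $\ell$. By Lemma 5 the holes converge in $C^3$. The limit $V$ is positive and harmonic outside the limit holes, with $V=0$ and $|\nabla V|=1$ on their boundaries.

Suppose $(1-a)/\rho$ is bounded, and take $N=d$. There is a single limit hole $\Sigma\subset\mathbb R^d$. By Lemma 4 it avoids the rotation axis, so $\Sigma\cong\overline{\mathbb D}\times S^m$, and its complement is connected. As $d\ge3$, the positive harmonic function $V$ has a finite limit $V_\infty>0$ at infinity. Then $1-V/V_\infty$ is the capacitary potential of $\Sigma$.

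Reichel's theorem [Re] states that a bounded $C^{2,\alpha}$ domain with connected exterior, whose capacitary potential has constant normal derivative, is a ball. This contradicts the topology of $\Sigma$.

Suppose instead that $a/\rho$ is bounded. The blow-up is planar, with $k$ disjoint congruent holes, each of area $\mathsf A$ and perimeter $\mathsf L$. At infinity,
$$V=\frac{k\mathsf L}{2\pi}\log|z|+\text{const}+O(1/|z|).$$
Stationarity with $Y=z$ on $B_R$ gives
$$2(\pi R^2-k\mathsf A)=R\int_{\partial B_R}\big(|\nabla V|^2+1-2(\partial_rV)^2\big).$$
Letting $R\to\infty$ yields $4\pi\mathsf A=k\mathsf L^2$. This contradicts the isoperimetric inequality. ∎

## 5. Small holes

Put $\delta=\min(a,1-a)$ if $d\ge3$, and $\delta=1$ if $d=2$. Let
$$R=\frac{\delta}{10k\rho},\qquad L=\log R .$$
The disc $B_{\delta/k}(a)$ lies in $P$, and on it $|\nabla^i\log w|\le C\delta^{-i}$ for $i=1,2$. By (2), $\Phi$ maps $\{1\le|\zeta|\le R\}$ into $\overline B_{\delta/(5k)}(a)$. So (4) holds for $0\le s\le L$.

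**Lemma 8.** *Consider a sequence in $\mathcal O$, not necessarily of solutions, with $\|h\|$ bounded and $R\to\infty$. Normalize $u$ so that $\int_{\partial K}|\nabla u|=2\pi$. Then:*

1. *$T+\sigma(a)\to0$ in $C^{3/4}(S^1)$. In particular $\Pi T\to0$ in $X$.*
2. *If $d\ge3$ and $a\ge1/2$, then eventually $T_1<0$.*
3. *If $d\ge3$ and $a\le\sqrt\rho$, then eventually $T_1>0$.*

*Proof.* Constants may depend on the bound for $\|h\|$. Note that $\rho\to0$, and that $U_s(0,\cdot)$ has mean $1$.

*A gradient bound.* We have $\Delta_Su+\lambda u=\mu$, where $\mu=|\nabla_Su|\,\mathcal H^{d-1}|_{\partial\Omega}$. The measure $\mu$ is a superposition, of total weight $2\pi k$, of volume measures of round $m$-spheres in $\partial\Omega$ (of point masses if $d=2$). So $\lambda\int u\le C$. By (3) and the mean value inequality for subsolutions, $\sup u\le C\int u$. Hence $\lambda u\le C$.

The Green function of $S^d$ has gradient $O(\operatorname{dist}^{1-d})$. The integral of $\operatorname{dist}(x,\cdot)^{1-d}$ over a round $(d-2)$-sphere at distance $r$ from $x$ is $O(1/r)$. Therefore
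$$|\nabla_Su|\le C/\operatorname{dist}(\cdot,\partial\Omega). \tag{10}$$
With Koebe's quarter theorem, this gives $|\nabla U|\le C$ for $1\le s\le L$, in the variables $(s,\theta)$.

Hopf's barrier gives $U_s(0,\cdot)\ge c\min U(2,\cdot)$, so $U(2,\cdot)\le C$. The maximum principle and boundary estimates now extend the bound $|\nabla U|\le C$ to $0\le s\le L$.

*Proof of (1).* Let $f$ be the right side of (4). Then $|f|\le Ce^{s-L}$. The angular mean $\bar U$ satisfies $\bar U'(0)=1$ and $|\bar U''|\le Ce^{s-L}$.

Let $\beta(s)=\|U(s,\cdot)-\bar U(s)\|_{L^2}$. Then $\beta(0)=0$, $\beta(L)\le C$, and $\beta''\ge\beta-Ce^{s-L}$ wherever $\beta>0$. By comparison, $\beta\le Ce^{3(s-L)/4}$. Local $W^{2,p}$ estimates give
$$|\nabla(U-s)|\le Ce^{3(s-L)/4}\ \text{ for }0\le s\le L,\qquad\|U_s(0,\cdot)-1\|_{C^{3/4}}\le CR^{-3/4}. \tag{11}$$
Also $\|\sigma\circ\Phi-\sigma(a)\|_{C^1(S^1)}\le C\rho$. This proves (1).

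*A formula for $T_1$.* By (11), $\log U_s=U_s-1+O(R^{-3/2})$ at $s=0$. Apply Green's identity on $[0,L]\times S^1$ to $U$ and the harmonic function $\psi=(e^{-s}-e^{s-2L})\cos\theta$. This gives
$$\pi T_1=\frac2R\int_0^{2\pi}U(L,\theta)\cos\theta\,d\theta+\iint\psi f\,ds\,d\theta+O(R^{-3/2}+\rho). \tag{12}$$

*Proof of (2).* Here $\delta=1-a$, and $\nabla\log w(a)=(\omega,0)$ with
$$\omega=-\frac{4ma}{1-a^4}\le-\frac1{2\delta}.$$
We have $\zeta\Phi'=\rho\zeta(1+O(e^{-2s}))$ and $\nabla\log w(\Phi)=(\omega,0)+O(\rho e^s/\delta^2)$. Together with (11), these give
$$f=\rho\omega e^s\cos\theta+e^{s-L}\,O\big(e^{-2s}+e^{3(s-L)/4}\big).$$
Hence $\iint\psi f=\pi\rho\omega L+O(1/R)$. The other terms in (12) are $O(1/R)$, because $|U_\theta|\le C$ and $\rho\le1/R$. Since $\rho\omega\le-c/R$, we get $T_1\le(C-cL)/R<0$.

*Proof of (3).* Here $\delta=a\to0$, and $|\nabla\log w|\le Ca$ on $B_{a/k}(a)$. So $|f|\le Ca\rho e^s$, and
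$$\Big|\iint\psi f\Big|\le Ca\rho L\le Ca^2L/R=o(1/R),$$
since $a^2L\le\rho\log(1/\rho)$. Also $\rho=o(1/R)$.

By (10), the functions $u(a\xi)-u(0)$ subconverge, away from the $k$-th roots of unity, to a harmonic function $v$. Its gradient is at most $C$ divided by the distance to the roots, and its flux around each root is $2\pi$. So $2\partial_\xi v$ is rational, vanishes at infinity, and has simple poles of residue $1$ at the roots. Thus $v=\log|\xi^k-1|$.

Now $\Phi(Re^{i\theta})/a\to1+e^{i\theta}/(10k)$. The function $v-\log|\xi-1|$ is harmonic inside this circle, with gradient $(\frac{k-1}2,0)$ at $1$. Therefore
$$\int_0^{2\pi}U(L,\theta)\cos\theta\,d\theta\longrightarrow\frac{\pi(k-1)}{20k}>0,$$
and (12) gives $T_1>0$. ∎

## 6. Proof of Theorem A

We use the Leray–Schauder degree for locally compact perturbations of the identity with compact zero set [GD]. It is invariant under homotopies defined on an open set, provided the zero set of the homotopy is compact.

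**The degree for small $\rho$.** By (3), if $\rho$ is small then $\lambda<\Lambda$ on the whole slice $\mathcal O_\rho$. So all zeros in this slice are solutions. By Proposition 7, Lemma 8 applies to them as $\rho\to0$. In particular they satisfy $\|h\|=\|\Pi T\|<\varepsilon_0$.

Let $d=2$. By Lemma 8(1), for small $\rho$ the map $\Pi T$ is compact on $\{\|h\|\le\varepsilon_0\}$ and satisfies $\|\Pi T\|<\varepsilon_0$ there. So $\mathcal F(\rho,\cdot)$ has degree $1$ on $\mathcal O_\rho$.

Let $d\ge3$, and put
$$a_-(\rho)=\tfrac12\inf\Big(\{\sqrt\rho\}\cup\{a:(\rho,a,h)\text{ is a solution for some }h\}\Big).$$
By Proposition 7(2), $a_-(\rho)/\rho\to\infty$. So for small $\rho$ the box
$$\mathcal B=(a_-,\tfrac12)\times\{\|h\|<\varepsilon_0\}$$
has closure in $\mathcal O_\rho$. By Lemma 8(2), it contains every zero in the slice. For small $\rho$, Lemma 8 also shows that:

* $(T_1,\Pi T)$ is compact on $\overline{\mathcal B}$, and $\|\Pi T\|<\varepsilon_0$ there;
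* $T_1>0$ on the face $a=a_-$;
* $T_1<0$ on the face $a=\frac12$.

So the linear homotopy from $\mathcal F$ to $(\frac14-a,\ h)$ has no zero on $\partial\mathcal B$. Thus $\mathcal F(\rho,\cdot)$ has degree $-1$ on $\mathcal O_\rho$.

**Continuation.** Suppose no solution has $\lambda=\Lambda$, and let $\mathcal O'=\mathcal O\cap\{\lambda<\Lambda\}$. The zeros of $\mathcal F$ in this open set are exactly the solutions with $\lambda\le\Lambda$. By Proposition 7(1), those with $\rho\ge\rho_0$ form a compact subset of $\mathcal O'$, for every $\rho_0>0$.

So the degree of $\mathcal F(\rho,\cdot)$ on $\mathcal O'_\rho$ is independent of $\rho$. It is $\pm1$ for small $\rho$. It is $0$ for $\rho=1$, where the slice is empty. This is a contradiction.

Hence some solution has $\lambda=\Lambda$. Lemmas 1 and 2 give the remaining assertions. ∎

## 7. Proof of Theorem B

Let $d=2$. Denote the equatorial hole of Section 2 by $K_1$, with parameters $(\rho_1,h_1)$.

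Add a hole $K_2\subset\mathbb D$ in the coordinate $(x_1+ix_2)/(1+x_3)$, together with its mirror image in the equator. Parametrize it by $\Phi_2=\rho_2\phi_{h_2}$, where $h_2$ is invariant under $\zeta\mapsto e^{2\pi i/k}\zeta$ instead of being even. In the definition of $\mathcal O$, require all $k+2$ holes to be disjoint.

Define $T^1$ and $T^2$ as before. Their first Fourier modes vanish by symmetry. Put
$$\Theta=(T^1_0-\log\rho_1)-(T^2_0-\log\rho_2),\qquad\mathcal F=(\Theta,\ h_1-\Pi T^1,\ h_2-\Pi T^2).$$
The parameter is $\rho_1$, and the unknowns are $(\log\rho_2,h_1,h_2)$. The equation $\Theta=0$ makes the two boundary values of $|\nabla_Su|$ agree.

Lemma 1 and Section 3 are unchanged. Lemmas 4 and 5 apply to each hole separately, since their proofs assume nothing about the size of the other holes.

**Compactness.** We claim that for each $\rho_0>0$, the solutions with $\max\rho_i\ge\rho_0$ form a compact subset of $\mathcal O$. By Lemma 5 and the proof of Proposition 7(1), it suffices to bound both areas $|K_i|$ from below.

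Take a sequence of such solutions. As in Step 2 of Lemma 6, $\lambda_j\to\lambda\in(0,2]$ and $u_j\to u\not\equiv0$. If both areas tend to zero, that step shows that $\{u=0\}$ is the equator. This is impossible, since $u$ vanishes at the poles.

Suppose one area tends to zero and the other is bounded below. By Lemma 5, the holes whose area is bounded below converge to discs at positive distance from all other holes. By convexity and symmetry, the remaining holes converge to points, or to arcs of the equator or of meridians. Arcs can arise only from the equatorial holes, and then they avoid the polar discs. There are two cases.

* *The arcs cover the equator.* Then $u1_{\{x_3>0\}}$ has Rayleigh quotient $\lambda$ and is supported in a hemisphere minus a disc. So $\lambda>2$, a contradiction.
* *They do not.* Then the limit holes are pairwise disjoint and their complement is connected. So $u$ is positive and superharmonic there. Centre a stereographic coordinate $\xi$ at a limit point or at an endpoint of a limit arc. On a small sector of opening $3\pi/2$, comparison gives $u\ge\epsilon\operatorname{Im}\xi^{2/3}$ for some $\epsilon>0$. This contradicts the Lipschitz bound $u\le C|\xi|$.

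The claim follows. In particular, $\rho_2\to0$ along solutions with $\rho_1\to0$. In that regime the holes shrink to distinct points. So Step 1 of Lemma 6 applies to each hole, and $h_1,h_2$ are bounded.

**Small holes.** Consider any sequence in $\mathcal O$ with $\rho_1,\rho_2\to0$ and $h_1,h_2$ bounded. As in (3), $\lambda\to0$. Let $2\pi\tau_i$ be the flux of $u$ through $\partial K_i$, normalized so that $\tau_1+\tau_2=1$. As in Lemma 8, $\lambda u\le C$.

Let $\bar u$ be the mean of $u$ over $S^2$. For $z\in\partial K_i$, Green's representation gives
$$0=\bar u+\frac1{2\pi}\int_{\partial K_i}\log|z-z'|\,d\mu(z')+O(1).$$
For $z'\in K_i$, the mean of $\log|\Phi_i(e^{i\theta})-z'|$ over $\theta$ is $\log\rho_i$. Averaging the last formula therefore gives
$$\tau_1\log(1/\rho_1)=\tau_2\log(1/\rho_2)+O(1). \tag{13}$$
Both sides tend to infinity, since $\max\tau_i\ge\frac12$.

For solutions, flux is proportional to perimeter, so $\tau_1/\tau_2$ is comparable to $\rho_1/\rho_2$. By (13), $\rho_1\log(1/\rho_1)$ is then comparable to $\rho_2\log(1/\rho_2)$. Hence $\log(\rho_2/\rho_1)$ is bounded along solutions.

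For any sequence with $\log(\rho_2/\rho_1)$ bounded, (13) gives $\tau_1/\tau_2\to1$. The proof of Lemma 8(1) then applies at both holes and gives $T^i=\log(\tau_i/2)+o(1)$ in $C^{3/4}$. Therefore
$$\Pi T^i\to0,\qquad\Theta=\log(\rho_2/\rho_1)+o(1).$$

So for small $\rho_1$, all solutions lie in the box
$$\{|\log(\rho_2/\rho_1)|<1,\ \|h_1\|<\varepsilon_0,\ \|h_2\|<\varepsilon_0\}.$$
On its closure $\lambda<\Lambda$. The linear homotopy from $\mathcal F$ to $(\log(\rho_2/\rho_1),h_1,h_2)$ has no zero on its boundary, so the degree is $1$. The continuation argument of Section 6 now gives a solution with $\lambda=\Lambda$. ∎

## References

[AC] H. W. Alt, L. A. Caffarelli, *Existence and regularity for a minimum problem with free boundary*, J. Reine Angew. Math. 325 (1981), 105–144.

[CV] M. Carducci, B. Velichkov, *A minimizing cone from Cartan polynomials in the Alt–Caffarelli problem*, arXiv:2609.35179.

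[DS] D. De Silva, *Free boundary regularity for a problem with right hand side*, Interfaces Free Bound. 13 (2011), 223–238.

[DJ] D. De Silva, D. Jerison, *A singular energy minimizing free boundary*, J. Reine Angew. Math. 635 (2009), 1–21.

[FTW] B. Firester, R. Tsiamis, Y. Wang, *Stability inequalities for one-phase cones*, arXiv:2601.16966.

[FTZ] B. Firester, R. Tsiamis, Z. Zhao, *Singularity models for the Bernoulli free boundary problem from isoparametric hypersurfaces*, arXiv:2609.31617.

[GD] A. Granas, J. Dugundji, *Fixed Point Theory*, Springer, 2003.

[HKM] C. Hines, J. Kolesar, P. McGrath, *New homogeneous solutions for the one-phase free boundary problem*, arXiv:2509.09409.

[Ho] G. Hong, *The singular homogeneous solutions to one phase free boundary problem*, Proc. Amer. Math. Soc. 143 (2015), 4009–4015.

[HL] W.-Y. Hsiang, H. B. Lawson, *Minimal submanifolds of low cohomogeneity*, J. Differential Geom. 5 (1971), 1–38.

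[JK] D. Jerison, N. Kamburov, *Free boundaries subject to topological constraints*, arXiv:1902.00158.

[KN] D. Kinderlehrer, L. Nirenberg, *Regularity in free boundary problems*, Ann. Scuola Norm. Sup. Pisa (4) 4 (1977), 373–391.

[KW] D. Kriventsov, G. S. Weiss, *Rectifiability, finite Hausdorff measure, and compactness for non-minimizing Bernoulli free boundaries*, Comm. Pure Appl. Math. 78 (2025).

[PZ] D. Parise, J. J. Zhu, *Uniqueness of free boundary minimal annuli*, arXiv:2609.17512.

[Po] Ch. Pommerenke, *Boundary Behaviour of Conformal Maps*, Springer, 1992.

[Re] W. Reichel, *Radial symmetry for elliptic boundary-value problems on exterior domains*, Arch. Rational Mech. Anal. 137 (1997), 381–394.

[Si] P. Sicbaldi, *Extremal domains of big volume for the first eigenvalue of the Laplace–Beltrami operator in a compact manifold*, Ann. Inst. H. Poincaré Anal. Non Linéaire 31 (2014), 1231–1265.

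[So] R. Souam, *Schiffer's problem and an isoperimetric inequality for the first buckling eigenvalue of domains on $S^2$*, Ann. Global Anal. Geom. 27 (2005), 341–354.

[We] G. S. Weiss, *Partial regularity for weak solutions of an elliptic free boundary problem*, Comm. Partial Differential Equations 23 (1998), 439–455.
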